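\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\lr}[1]{\langle #1 \rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}

\title[The hard disk Fermi gas]
{Global well-posedness and scattering for the hard disk Boltzmann--Fermi--Dirac equation with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spatially inhomogeneous Boltzmann equation for Fermi--Dirac particles in the plane is globally well-posed for data of arbitrary size, for the cutoff Maxwellian molecule, hard potential and hard disk models. The data need only obey the Pauli bound and decay rapidly in velocity. The solution is unique among all solutions satisfying the energy inequality. If the data also decay in space, the solution obeys the pointwise bounds of free transport for all times and scatters. The hard disk model is energy critical. Our main tool for it is a planar counterpart of the estimate of He, Jiang, Kuo and Liang, according to which the gain term for hard potentials is more integrable than Young's inequality predicts.
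\end{abstract}

\maketitle

\section{Introduction and Main results}

This paper concerns the kinetic equation of Nordheim~\cite{Nor28} and Uehling and Uhlenbeck~\cite{UU33} for a gas of fermions,
\begin{equation}\label{BFD}
\partial_t f+v\cdot\nabla_x f=Q(f),\qquad f(0,x,v)=f_0(x,v),
\end{equation}
posed in $(0,\infty)\times\R^2\times\R^2$, with
\[
Q(f)=\int_{\R^2}\int_{S^1}\big[f'f'_*(1-f)(1-f_*)-ff_*(1-f')(1-f'_*)\big]B(v-v_*,\omega)\,d\omega dv_*.
\]
Here $f_*,f',f'_*$ are the values of $f(t,x,\cdot)$ at $v_*$ and at
\[
v'=v-[\omega\cdot(v-v_*)]\omega,\qquad v'_*=v_*+[\omega\cdot(v-v_*)]\omega .
\]
The unknown obeys the Pauli bound $0\le f\le 1$. The collision kernel is
\begin{equation}\label{kernel}
B(v-v_*,\omega)=|v-v_*|^{\gamma}\,b(|\cos\theta|),\qquad 0\le\gamma\le1,
\end{equation}
where $\theta$ is the angle between $v-v_*$ and $\omega$, and $b\ge0$ is bounded and not a.e.\ zero. The case $\gamma=0$ gives Maxwellian molecules, $0<\gamma<1$ gives hard potentials, and $\gamma=1$, $b(s)=s$ gives hard disks, the hard spheres of the plane. The gain and loss parts of $Q(f)$ are dominated by the classical terms $Q^{\pm}(f,f)$, where
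\[
Q^+(g,h)=\iint g'h'_*\,B\,d\omega dv_*,\qquad Q^-(g,h)=\iint g\,h_*\,B\,d\omega dv_* .
\]

The large data theory of the Fermi--Dirac equation starts with Dolbeault~\cite{Dol94}, who proved global existence and uniqueness when $B$ is integrable in $(v-v_*,\omega)$; see Allemand~\cite{All10} for general domains. For such kernels the Pauli bound makes the collision frequency bounded. No kernel of the form~\eqref{kernel} is integrable. Lions~\cite{Lio94b} constructed global weak solutions for general cutoff kernels by compactness, and Lu~\cite{Lu08} did so for very soft potentials. The compactness method gives neither uniqueness nor conservation of energy, and it does not exclude that the density becomes infinite in finite time.

For hard potentials in three dimensions, uniqueness is known for the spatially homogeneous equation~\cite{LW03,AP25} and in perturbative regimes, see for example~\cite{OW22}. Arkeryd and Nouri~\cite{AN15} treated large data in one space dimension for a related equation for anyons. The closest large data result in several space dimensions is due to Golding and Henderson~\cite{GH26}. They construct global smooth solutions of the Landau--Fermi--Dirac equation with Coulomb potential, a very soft interaction, by using the Pauli bound to propagate decay in velocity. To our knowledge, large data well-posedness of~\eqref{BFD} has been open for every kernel~\eqref{kernel}.

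The difficulty can be read from scaling. If $f$ is a solution, so is
\[
f(\mu^{2+\gamma}t,\mu^{1+\gamma}x,v/\mu),\qquad\mu>0 .
\]
This function has the same maximum as $f$, while its density is multiplied by $\mu^2$ and its kinetic energy by $\mu^{2-2\gamma}$. Thus the Pauli bound alone does not forbid concentration, and for hard disks the problem is energy critical.

Our starting point is the work of He, Jiang, Kuo and Liang~\cite{HJKL24}. The convolution inequalities of~\cite{ACG10} for hard potentials bound $Q^+$ from $L^p\times L^q$ to $L^r$, with weights, on Young's line $1/p+1/q=1+1/r$. In~\cite{HJKL24} the Radon transform structure of $Q^+$, found by Lions~\cite{Lio94a}, is used to go beyond this line in three dimensions. The result is then combined with the dispersion of free transport and the sign of the loss term to solve the classical equation for small data. See~\cite{AL25} for further estimates of this kind. We use the following planar form of their idea.

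\begin{thm}\label{T:gain}
Let $\gamma=1$ and let $g,h\ge0$ be supported in $\{|v|\le R\}$. Then
\begin{equation}\label{L3}
\|Q^+(g,h)\|_{L^3}\le CR^{1/3}\big(\|g\|_{L^1}\|h\|_{L^{3/2}}+\|g\|_{L^{3/2}}\|h\|_{L^1}\big).
\end{equation}
\end{thm}

Under the Pauli bound, \eqref{L3} controls the gain term by the power $5/3$ of the density, where Young's line gives the power $4/3$. This surplus allows us to solve the critical problem without smallness.

To state the results, put $U(t)g(x,v)=g(x-tv,v)$ and $\|g\|_{L^1_2}=\iint\lr{v}^2|g|\,dxdv$. A \emph{finite energy solution} of~\eqref{BFD} is a measurable function $0\le f\le1$ such that, for every $t$,
\begin{equation}\label{mild}
\|f(t)\|_{L^1_2}\le\|f_0\|_{L^1_2}<\infty,\qquad f(t)=U(t)f_0+\int_0^tU(t-s)Q(f)(s)\,ds .
\end{equation}
The integral makes sense by Lemma~\ref{L:loc}. The inequality in~\eqref{mild} holds for any weak limit of conservative approximations. The class of data is
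\[
\cD=\{f_0:\ 0\le f_0\le1,\ \lr{v}^mf_0\in L^1_{x,v}\cap L^\infty_{x,v}\ \text{for all }m\}.
\]

\begin{thm}\label{T:main}
Let $B$ be given by~\eqref{kernel} with $0\le\gamma\le1$, and let $f_0\in\cD$. Then~\eqref{BFD} has exactly one finite energy solution $f$ on $[0,\infty)$. It conserves mass, momentum and energy, and
\begin{equation}\label{decay}
\sup_{0\le t\le T}\|\lr{v}^mf(t)\|_{L^1_{x,v}\cap L^\infty_{x,v}}<\infty\qquad\text{for all }m,T .
\end{equation}
Every finite energy solution $\bar f$, with any datum $\bar f_0$, satisfies
\begin{equation}\label{stab}
\sup_{0\le t\le T}\|f(t)-\bar f(t)\|_{L^1_2}\le C(T,f_0)\|f_0-\bar f_0\|_{L^1_2}.
\end{equation}
\end{thm}

\begin{thm}\label{T:scat}
Suppose in addition that $(1+|x|+|v|)^mf_0$ is bounded for all $m$. Then there is a function $f_\infty$ such that, for all $m$ and all $t\ge0$,
\begin{align}
f(t,x+tv,v)&\le C_m(1+|x|+|v|)^{-m},\label{unif}\\
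|f(t,x+tv,v)-f_\infty(x,v)|&\le C_m(1+t)^{-1-\gamma}(1+|x|+|v|)^{-m}.\label{rate}
\end{align}
\end{thm}

\begin{rem}
No smallness or regularity is assumed. The data may contain vacuum and saturated regions; for instance $f_0$ may be the indicator function of any bounded measurable set in phase space.
\end{rem}

\begin{rem}
The results are specific to the plane. In three dimensions the hard sphere model is energy supercritical and our argument does not apply. We do not treat the torus.
\end{rem}

\begin{rem}
The main step for hard disks is a bound for the density in $L^{5/2}_x$. If this norm is large at some time, we show that many disjoint ranges of speeds each carry a fixed amount of energy at that time. This counting of scales is modeled on Tao's quantitative version~\cite{Tao19} of the theorem of Escauriaza, Seregin and \v{S}ver\'ak~\cite{ESS03} for the Navier--Stokes equations. The positivity of the gain term takes the place of backward uniqueness. The space-time bound that we need comes from Serre's compensated integrability~\cite{Ser18,Ser19}, localized in the spirit of Bourgain's Morawetz estimate~\cite{Bou99}.
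\end{rem}

Section~\ref{S2} contains the estimates for the gain term. In Section~\ref{S3} we truncate and decompose the equation, and reduce~\eqref{decay} to a bound for the moments. The density is estimated in Section~\ref{S4} and the moments in Section~\ref{S5}. Theorems~\ref{T:main} and~\ref{T:scat} are proved in Section~\ref{S6}. The results quoted from the literature are stated in Section~\ref{S7}.

\medskip
\noindent{\bf Notations}\hfil\\
We write $\lr{v}=(1+|v|^2)^{1/2}$, $D=\partial_t+v\cdot\nabla_x$ and $f^\#(t,x,v)=f(t,x+tv,v)$. Equations involving $D$ are understood along almost every characteristic. The letters $V,W$ denote dyadic numbers $1,2,4,\dots$, and $\mathbf 1_V$ is the indicator function of $\{V\le\lr{v}<2V\}$. For $0\le f\le1$ we set
\[
\rho=\int f\,dv,\qquad e=\int\lr{v}^2f\,dv,\qquad f_V=\mathbf 1_Vf,\qquad\rho_V=\int f_V\,dv,
\]
and $f_{\le V},\rho_{\le V}$ are the sums of $f_W,\rho_W$ over $W\le V$. Among functions with values in $[0,1]$ and given integral, the indicator function of a centered disk minimizes $\int|v|^2f\,dv$. Hence
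\begin{equation}\label{pauli}
\rho^2\le2\pi\int|v|^2f\,dv\le 2\pi e,\qquad\text{and clearly}\quad\rho_{\le V}\le4\pi V^2 .
\end{equation}
Finally $P_f=(1-f')(1-f'_*)$ and $\Delta\phi=\phi'+\phi'_*-\phi-\phi_*$. The usual changes of variables give, whenever the terms are integrable,
\begin{equation}\label{weak}
\int Q(f)\phi\,dv=\frac12\iiint ff_*P_f\,\Delta\phi\;B\,d\omega dv_*dv .
\end{equation}

\section{$L^p$ estimates for the gain term}\label{S2}

For fixed $\omega$ write $v_*=v+s\omega+r\omega^\perp$. Then $v'=v+s\omega$ and $v'_*=v+r\omega^\perp$, so for $g,h\geq 0$
\begin{equation}\label{carleman}
Q^+(g,h)(v)\le C\int_{S^1}\iint_{\R^2}(s^2+r^2)^{\gamma/2}g(v+s\omega)h(v+r\omega^\perp)\,dsdr\,d\omega .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:gain}]
Consider first the part $|r|\le|s|$ of~\eqref{carleman}. There the kernel is at most $C|s|$, and $|s|$ is the Jacobian of the two-to-one map $(s,\omega)\mapsto y=v+s\omega$. So this part is bounded by
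\[
C\int_{\R^2}g(y)\,\mathbb T_yh(v)\,dy,
\]
where $\mathbb T_yh(v)$ is the integral of $h$ over the line through $v$ orthogonal to $v-y$. In polar coordinates $v=y+\sigma\xi$, with $\sigma>0$ and $\xi\in S^1$, we have $\mathbb T_yh(v)=\mathcal Rh(\xi,y\cdot\xi+\sigma)$, where $\mathcal R$ is the Radon transform. If $|y|\le R$, this vanishes for $\sigma>2R$. By Theorem~\ref{T:OS},
\[
\|\mathbb T_yh\|_{L^3}^3=\int_{S^1}\int_0^{2R}|\mathcal Rh(\xi,y\cdot\xi+\sigma)|^3\sigma\,d\sigma d\xi\le CR\|h\|_{L^{3/2}}^3 .
\]
Minkowski's inequality in $y$ gives the first term of~\eqref{L3}. The part $|s|\le|r|$ gives the second one, after exchanging $\omega$ and $\omega^\perp$.
\end{proof}

The next two estimates use the Pauli bound and hold for all $0\le\gamma\le1$.

\begin{lem}\label{L:sup}
If $0\le g,h\le1$ are supported in $\{|v|\le R\}$ and $R\ge1$, then
\[
\|Q^+(g,h)\|_{L^\infty}\le CR\,\|g\|_{L^1}^{1/2}\|h\|_{L^1}^{1/2}.
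\]
\end{lem}
\begin{proof}
In~\eqref{carleman} we have $s^2+r^2=|v'-v'_*|^2\le4R^2$. Since $0\le g\le1$,
\[
\int_{S^1}\Big(\int_\R g(v+s\omega)\,ds\Big)^2d\omega\le4\int_{S^1}\int_\R g(v+s\omega)|s|\,dsd\omega=8\|g\|_{L^1}.
\]
The same holds for $h$, and we apply the Cauchy--Schwarz inequality in $\omega$.
\end{proof}

\begin{lem}\label{L:loc}
If $0\le f\le1$, then $\int_{|v|\le R}Q^\pm(f,f)\,dv\le C_R\,e$.
\end{lem}
\begin{proof}
For $|v|\le R$ we have $Q^-(f,f)\le C_R\,e$. As $\omega$ runs over $S^1$, the point $v'$ runs twice, at constant speed, over the circle with diameter $[v,v_*]$. The part of this circle inside a disk of radius $R$ has length at most $2\pi R$. Hence
\[
\int_{|v|\le R}Q^+(f,f)\,dv\le C\iint ff_*|v-v_*|^\gamma\min\Big\{1,\frac R{|v-v_*|}\Big\}dv_*dv\le CR^\gamma\rho^2,
\]
and~\eqref{pauli} applies.
\end{proof}

\section{Decomposition of the truncated equation}\label{S3}

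For the proof of scattering we allow a time dependent factor in the equation. Fix $T>0$, a measurable function $\lambda:[0,T]\to[0,1]$ and $f_0\in\cD$, and consider
\begin{equation}\label{BFDl}
Df=\lambda(t)Q(f),\qquad f(0)=f_0 .
\end{equation}
For $n\geq2$ let $B_n=B$ if $\lr{v},\lr{v_*},\lr{v'},\lr{v'_*}$ are all less than $n$, and $B_n=0$ otherwise. Let $Q_n$ be the operator with kernel $B_n$. Formula~\eqref{weak} holds for it as well. The truncated problem is
\begin{equation}\label{trunc}
Df^n=\lambda(t)Q_n(f^n),\qquad f^n(0)=f_0\mathbf 1_{\{\lr{v}<n\}} .
\end{equation}

It is solved as in~\cite{Dol94}. Put $[f]=\min\{1,\max\{f,0\}\}$. The map $f\mapsto Q_n([f])$ is globally Lipschitz on $L^1\cap L^\infty$, so Picard iteration solves $Df=\lambda Q_n([f])$ on $[0,T]$. Since $Q_n([f])\ge0$ where $f\le0$, and $Q_n([f])\le0$ where $f\ge1$, the solution takes values in $[0,1]$. We obtain a solution $f^n\in C([0,T];L^1)$ of~\eqref{trunc}, supported in $\{\lr{v}<n\}$. By~\eqref{weak} it satisfies the local and global conservation laws of mass, momentum and energy.

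\begin{thm}\label{T:apriori}
For every $m$ there is $C_m$, independent of $n$, such that
\[
\sup_{0\le t\le T}\|\lr{v}^mf^n(t)\|_{L^1\cap L^\infty}\le C_m .
\]
\end{thm}

Until the end of Section~\ref{S5} we write $f=f^n$. Constants may depend on $\gamma,b,T,f_0$ and on the order of the weight, but never on $n$. All dyadic sums have finitely many nonzero terms. With $E=\|f_0\|_{L^1_2}$ we have, for all $t$,
\begin{equation}\label{energy}
\int e\,dx\le E,\qquad\int\rho_V\,dx\le EV^{-2},\qquad\int\rho^2dx\le2\pi E .
\end{equation}
Write~\eqref{trunc} as
\begin{equation}\label{nuGamma}
Df+\nu f=\Gamma=\sum_W\Gamma_W,
\end{equation}
where
\[
\nu=\lambda\iint f_*P_f\,B_n\,d\omega dv_*,\qquad\Gamma=\lambda\iint f'f'_*(1-f)(1-f_*)B_n\,d\omega dv_*,
\]
and $\Gamma_W$ is the part of the last integral where $W\le\max\{\lr{v'},\lr{v'_*}\}<2W$. As $\nu\ge0$,
\begin{equation}\label{duhamel}
f(t)\le U(t)f_0+\sum_W\int_0^tU(\tau)\Gamma_W(t-\tau)\,d\tau .
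\end{equation}

\begin{lem}\label{L:Gamma}
The function $\Gamma_W$ is supported in $\{\lr{v}<3W\}$, so $\mathbf 1_V\Gamma_W=0$ unless $W\ge V/2$. At every $(t,x)$,
\begin{align}
\|\Gamma_W\|_{L^1_v}&\le C\lambda W^\gamma\rho_W\rho_{\le W},\label{G1}\\
\|\Gamma_W\|_{L^\infty_v}&\le CW(\rho_W\rho_{\le W})^{1/2},\label{Ginf}\\
\|\Gamma_W\|_{L^3_v}&\le C\lambda W^{1/3}\rho_W^{2/3}\rho_{\le W}\qquad\text{if }\gamma=1 .\label{G3}
\end{align}
\end{lem}
\begin{proof}
The support property follows from $\lr{v}^2\le\lr{v'}^2+\lr{v'_*}^2<8W^2$. We have
\[
\Gamma_W\le\lambda\big(Q^+(f_W,f_{\le W})+Q^+(f_{\le W},f_W)\big).
\]
Integration in $v$ gives~\eqref{G1}, and Lemma~\ref{L:sup} gives~\eqref{Ginf}. For~\eqref{G3} we use Theorem~\ref{T:gain}, the bound $\|g\|_{L^{3/2}}\le\|g\|_{L^1}^{2/3}$ for $0\le g\le1$, and $\rho_W\rho_{\le W}^{2/3}\le\rho_W^{2/3}\rho_{\le W}$.
\end{proof}

The $L^1$ part of Theorem~\ref{T:apriori} is Theorem~\ref{T:moments} below. We show now that it implies the $L^\infty$ part.

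\begin{proof}[Proof of Theorem~\ref{T:apriori}, assuming Theorem~\ref{T:moments}]
Let $q>32$. By Theorem~\ref{T:moments}, $\|\rho_W(s)\|_{L^1}\le CW^{-q}$. By~\eqref{Ginf} and~\eqref{pauli},
\begin{equation}\label{Ginf2}
\|\Gamma_W\|_{L^\infty_v}\le CW^2\rho_W^{1/2}\le CW^{5/2}\rho_W^{1/4}.
\end{equation}
H\"older's inequality gives
\[
\int_{|v|\le3W}\rho_W^{1/4}(s,x-\tau v)\,dv\le CW^{3/2}\tau^{-1/2}\|\rho_W(s)\|_{L^1}^{1/4}.
\]
Multiplying~\eqref{duhamel} by $\mathbf 1_V$ and integrating in $v$, we find
\[
\|\rho_V(t)\|_{L^\infty}\le CV^{2-q}+C\sum_{W\ge V/2}W^{4-q/4}\le CV^{4-q/4}.
\]
The first inequality of~\eqref{Ginf2} now yields $\Gamma_W\le CW^{4-q/8}$. Then~\eqref{duhamel} and the support property give $f\le C\lr{v}^{4-q/8}$, and $q$ is arbitrary.
\end{proof}

\section{$L^{5/2}$ boundedness of the density}\label{S4}

In this section $\gamma=1$. Put
\[
G(t)=\int\rho(t,x)^{5/2}dx\quad(0\le t\le T),\qquad G(t)=0\quad(t<0).
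\]
The function $G$ is continuous on $[0,T]$, because $f\in C([0,T];L^1)$ and $\rho\le\pi n^2$.

\begin{thm}\label{T:density}
If $\gamma=1$, then $G(t)\le C$ for $0\le t\le T$, uniformly in $n$.
\end{thm}

The proof uses three lemmas. The first one bounds time averages of $G$ in a scale invariant way.

\begin{lem}\label{L:morrey}
For every interval $I=[t_1,t_2]\subset[0,T]$ we have $\int_IG\,dt\le C|I|^{2/3}$.
\end{lem}
\begin{proof}
The $3\times3$ matrix $A(t,x)=\int(1,v)\otimes(1,v)f\,dv$ is positive semidefinite. Its rows are divergence free in $(t,x)$, by the local conservation of mass and momentum. Where $\rho>0$ we have $\det A=\rho\det\Pi$, with $\Pi=\int(v-\bar v)\otimes(v-\bar v)f\,dv$ and $\bar v$ the mean velocity. An area preserving affine change of $v$ makes $\bar v=0$ and $\Pi$ a multiple of the identity. It leaves $\rho$, $\det\Pi$ and the Pauli bound unchanged. Thus~\eqref{pauli} gives $2\sqrt{\det\Pi}\ge\rho^2/(2\pi)$, that is,
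\begin{equation}\label{det}
\sqrt{\det A}\ge\rho^{5/2}/(4\pi).
\end{equation}

Let $R=|I|^{2/3}$. Take $\chi\in C^1_c((-1,2)^2)$ with $0\le\chi\le1$ and $\chi=1$ on $[0,1]^2$. For $j\in\mathbb Z^2$ put $\Omega_j=R(j+(-1,2)^2)$ and
\[
A_j=\mathbf 1_I(t)\chi(x/R-j)A,\qquad e_j(t)=\int_{\Omega_j}e\,dx,\qquad\bar e_j=e_j(t_1)+e_j(t_2)+\frac1{|I|}\int_Ie_j\,dt .
\]
Then $\sum_j\bar e_j\le27E$. By~\eqref{pauli} and the Cauchy--Schwarz inequality,
\[
\int_{\Omega_j}\rho\,dx\le CRe_j^{1/2},\qquad\int_{\Omega_j}\int|v|f\,dvdx\le CR^{1/2}e_j^{3/4}.
\]
The divergence of $A_j$ consists of boundary terms at $t_1$ and $t_2$ and of a term containing $R^{-1}\nabla\chi$. Note that $|I|/R=R^{1/2}$. By Jensen's inequality, the divergence of the first row has total mass at most
\[
C\big(R\bar e_j^{1/2}+R^{1/2}\cdot R^{1/2}\bar e_j^{3/4}\big)\le CR\bar e_j^{1/2},
\]
and that of the other two rows has total mass at most
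\[
C\big(R^{1/2}\bar e_j^{3/4}+R^{1/2}\bar e_j\big)\le CR^{1/2}\bar e_j^{3/4}.
\]
Serre's inequality in the form~\eqref{serre2} gives $\iint\sqrt{\det A_j}\,dxdt\le CR\bar e_j$. We sum over $j$ and use~\eqref{det}.
\end{proof}

The second lemma rests on Theorem~\ref{T:gain}. It says that if $G$ reaches a level $N$ which its past averages do not exceed, then the particles with speed comparable to $N$ carry a fixed amount of energy.

\begin{lem}\label{L:band}
There are $K\ge2$, $N_0\geq1$ and $c_1>0$ with the following property. Suppose that $N\ge N_0$, $t\in[0,T]$ and
\begin{equation}\label{record}
G(t)\ge N,\qquad\int_0^rG(t-\tau)\,d\tau\le Nr\quad\text{for all }r>0 .
\end{equation}
Then, with $\mathcal B_N=\{v: N/K<\lr{v}\le KN\}$,
\begin{equation}\label{band}
\iint_{\R^2\times\mathcal B_N}f(t)\,dxdv\ge c_1N^{-2}.
\end{equation}
\end{lem}
\begin{proof}
By Jensen's inequality and the layer cake formula, \eqref{record} implies
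\begin{equation}\label{layer}
\int_0^\infty k(\tau)G(t-\tau)^a\,d\tau\le N^a\int_0^\infty k(\tau)\,d\tau
\end{equation}
for $0<a\le1$ and every nonincreasing $k\ge0$. From~\eqref{G3}, $\rho_W\le\rho$, H\"older's inequality and~\eqref{energy} we get
\begin{align*}
\|\Gamma_W\|_{L^{3/2}_xL^3_v}&\le CW^{1/3}\|\rho^{5/3}\|_{L^{3/2}}=CW^{1/3}G^{2/3},\\
\|\Gamma_W\|_{L^1_xL^3_v}&\le CW^{1/3}\int\rho_W^{5/9}\rho^{10/9}dx\le CW^{1/3-10/9}G^{4/9}.
\end{align*}
Let $J_W(\tau)=\|U(\tau)\Gamma_W(t-\tau)\|_{L^{5/2}_xL^1_v}$. We apply H\"older's inequality on $\{|v|\le3W\}$ before and after the dispersive estimate~\eqref{disp}. For $1\le p\le5/2$ this gives
\[
J_W(\tau)\le CW^{2(1-\frac1p)+\frac2{15}}\,\tau^{-2(\frac1p-\frac25)}\|\Gamma_W(t-\tau)\|_{L^p_xL^3_v}.
\]
The choices $p=3/2$ and $p=1$ yield
\[
J_W(\tau)\le C\min\big\{W^{\frac{17}{15}}\tau^{-\frac8{15}}G(t-\tau)^{\frac23},\ W^{-\frac{29}{45}}\tau^{-\frac65}G(t-\tau)^{\frac49}\big\}.
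\]
Let $\tau_0=W^{-8/3}N^{-1/3}$. We use the first bound for $\tau\le\tau_0$ and the second one for $\tau>\tau_0$. By~\eqref{layer}, with $k=\tau^{-8/15}\mathbf 1_{\{\tau\le\tau_0\}}$ and with $k=\max\{\tau,\tau_0\}^{-6/5}$,
\begin{equation}\label{JW}
\int_0^tJ_W\,d\tau\le CW^{\frac{17}{15}}N^{\frac23}\tau_0^{\frac7{15}}+CW^{-\frac{29}{45}}N^{\frac49}\tau_0^{-\frac15}\le CN^{\frac25}\Big(\frac NW\Big)^{\frac19}.
\end{equation}

Split $\rho(t)=\rho^{\rm lo}+\rho^{\rm mid}+\rho^{\rm hi}$ according to $\lr{v}\le N/K$, $v\in\mathcal B_N$ and $\lr{v}>KN$. The density of $U(t)f_0$ is bounded in $L^1\cap L^\infty$. Only the terms with $W>KN/3$ in~\eqref{duhamel} contribute to $\rho^{\rm hi}$, so~\eqref{JW} gives
\[
\|\rho^{\rm hi}\|_{L^{5/2}}\le C+CN^{2/5}K^{-1/9}.
\]
Since $\rho^{\rm lo}\le\pi(N/K)^2$, \eqref{energy} gives $\|\rho^{\rm lo}\|_{L^{5/2}}\le C(N/K)^{2/5}$. These constants do not depend on $K$. As $\|\rho(t)\|_{L^{5/2}}\ge N^{2/5}$, we can fix $K$ and $N_0$ so that $\|\rho^{\rm mid}\|_{L^{5/2}}\ge N^{2/5}/2$. Finally $\rho^{\rm mid}\le\pi K^2N^2$, so
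\[
2^{-5/2}N\le(\pi K^2N^2)^{3/2}\int\rho^{\rm mid}dx ,
\]
which is~\eqref{band}.
\end{proof}

The third lemma says that part of this energy stays in $\mathcal B_N$ for a time of order $N^{-3}$.

\begin{lem}\label{L:persist}
For every $L>0$ there is $c_2>0$ such that the following holds. If $N\geq N_0$, \eqref{band} holds at time $t$, and $t\le t_*\le\min\{T,t+LN^{-3}\}$, then
\[
\iint_{\R^2\times\mathcal B_N}\lr{v}^2f(t_*)\,dxdv\ge c_2 .
\]
\end{lem}
\begin{proof}
Here constants may depend on $K$ and $L$. Let $v\in\mathcal B_N$. Splitting the integral at $\lr{v_*}=N$ and using $f\le1$, we obtain
\[
\nu\le C\int(\lr{v}+\lr{v_*})f_*\,dv_*\le C(N^3+N^{-1}e).
\]
Since $\Gamma\ge0$, \eqref{nuGamma} gives
\[
f^\#(t_*)\ge f^\#(t)\exp(-C-C\Theta),\qquad\Theta(x,v)=N^{-1}\int_t^{t_*}e(s,x+sv)\,ds .
\]
By~\eqref{energy}, the integral of $\Theta$ over $\R^2\times\mathcal B_N$ is at most $C_1N^{-2}$, with $C_1=\pi K^2LE$. Hence the subset where $\Theta>2C_1/c_1$ has measure at most $c_1N^{-2}/2$. Because $f\le1$, the integral of $f^\#(t)$ over the rest of $\R^2\times\mathcal B_N$ is at least $c_1N^{-2}/2$. On that set $f^\#(t_*)\ge cf^\#(t)$ and $\lr{v}^2\ge N^2/K^2$.
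\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:density}]
Fix $t_*\in(0,T]$ and let $N_0\le N<G(t_*)$. Let $t_N$ be a minimum point on $[0,t_*]$ of the $C^1$ function
\[
\Phi(t)=\int_0^t(G(s)-N)\,ds .
\]
Since $\Phi'(t_*)>0$, we have $t_N<t_*$, and therefore $G(t_N)\ge N$. The inequalities $\Phi(t_N)\le\Phi(s)$ for $0\le s\le t_N$ give the second condition of~\eqref{record} at $t=t_N$. From $\Phi(t_N)\le\Phi(t_*)$ and Lemma~\ref{L:morrey},
\[
N(t_*-t_N)\le\int_{t_N}^{t_*}G\,ds\le C(t_*-t_N)^{2/3},
\]
so $t_*-t_N\le LN^{-3}$ with a fixed $L$. By Lemmas~\ref{L:band} and~\ref{L:persist},
\[
\iint_{\R^2\times\mathcal B_N}\lr{v}^2f(t_*)\,dxdv\ge c_2\qquad\text{whenever }N_0\le N<G(t_*).
\]
The sets $\mathcal B_N$ with $N=N_0K^{2j}$, $j=0,1,\dots$, are disjoint. By~\eqref{energy}, at most $E/c_2$ of these numbers $N$ lie below $G(t_*)$. Hence $G(t_*)\le N_0K^{2E/c_2}$.
\end{proof}

\section{Boundedness of the moments}\label{S5}

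We return to the whole range $0\le\gamma\le1$. Let $M_q(t)=\iint\lr{v}^qf\,dxdv$.

\begin{thm}\label{T:moments}
For every $q\ge4$ we have $\sup_{[0,T]}M_q\le C$, uniformly in $n$.
\end{thm}

Define
\[
\cC_V=V^\gamma\int_0^T\!\!\int\lambda\,\rho_V\rho_{\le V}\,dxdt,\qquad X_V=\int_0^T\!\!\int\rho_V^2\,dxdt .
\]
By~\eqref{G1}, $\|\Gamma_W\|_{L^1_{t,x,v}}\le C\cC_W$. The sum $\sum_V V^q\cC_V$ is finite for each $n$. So Theorem~\ref{T:moments} follows from the next two propositions, by taking $\varepsilon$ small.

\begin{prop}\label{P:povzner}
For $q\ge4$,
\[
\sup_{[0,T]}M_q+\sum_VV^q\cC_V\le C+C\sum_VV^{q+\gamma}X_V .
\]
\end{prop}

\begin{prop}\label{P:X}
For $q\ge4$ and every $\varepsilon>0$,
\[
\sum_VV^{q+\gamma}X_V\le\varepsilon\sum_VV^q\cC_V+C_\varepsilon .
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{P:povzner}]
This is an inequality of Povzner type~\cite{Pov62}, in which we must account for the collisions blocked by the Pauli factors. Let $\phi=\lr{v}^q$. By~\eqref{weak} and symmetry,
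\begin{equation}\label{Mq}
M_q'=\lambda\int\!\!\iiint_{|v_*|\le|v|}ff_*P_f\,\Delta\phi\;B_n\,d\omega dv_*dv\,dx .
\end{equation}
For $|v_*|\le|v|$, conservation of energy gives
\begin{equation}\label{pov}
\Delta\phi\le(\lr{v}^2+\lr{v_*}^2)^{q/2}-\lr{v}^q\le C\lr{v}^{q-2}\lr{v_*}^2 .
\end{equation}
Parametrize $\omega$ by the oriented angle $\theta$. Choose $\delta>0$ so that $b(|\cos\theta|)$ has positive integral over $\Sigma=\{\theta:|\cos\theta|\ge\delta,\ |\sin\theta|\ge\delta\}$. For a small $\kappa\in(0,\delta/4)$ put
\[
I_1=\iint_{\lr{v_*}\le\kappa\lr{v}}\lr{v}^{q+\gamma}ff_*\,dv_*dv,\qquad I_2=\iint_{\kappa\lr{v}<\lr{v_*}\le\lr{v}}\lr{v}^{q+\gamma}ff_*\,dv_*dv .
\]
We estimate the inner integral of~\eqref{Mq}. By~\eqref{pov}, the region of $I_2$ contributes at most $CI_2$, and the region of $I_1$ with $\theta\notin\Sigma$ contributes at most $C\kappa^2I_1$.

Now let $\lr{v_*}\le\kappa\lr{v}$ and $\theta\in\Sigma$. The ratio $|v-v_*|/\lr{v}$ lies in $[1-\kappa,1+\kappa]$, and
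\[
|v'-v_*|=|v-v_*||\sin\theta|,\qquad|v'_*-v_*|=|v-v_*||\cos\theta| .
\]
So $\lr{v'}/\lr{v}$ and $\lr{v'_*}/\lr{v}$ are within $2\kappa$ of $|\sin\theta|$ and $|\cos\theta|$ respectively. Since $\sin^4\theta+\cos^4\theta\le1-2\delta^4$, for all small $\kappa$ we have
\begin{equation}\label{slow}
\tfrac\delta2\lr{v}\le\lr{v'},\lr{v'_*}\le\lr{v},\qquad\Delta\phi\le-\delta^4\lr{v}^q .
\end{equation}
In particular $B_n=B$ here whenever $f(v)\ne0$. As $P_f\ge1-f'-f'_*$ and $f_*\le1$, this region contributes at most
\[
-cI_1+C\int\lr{v}^{q+\gamma}f(v)\int_\Sigma\int_{\lr{v_*}\le\kappa\lr{v}}(f'+f'_*)\,dv_*d\theta\,dv,
\]
with $c>0$ independent of $\kappa$. For fixed $v$ and $\theta$, the maps $v_*\mapsto v'$ and $v_*\mapsto v'_*$ are similarities with Jacobians $\cos^2\theta$ and $\sin^2\theta$, both at least $\delta^2$. By~\eqref{slow}, the last term is therefore at most $CI_2$.

Fixing $\kappa$ small, we arrive at
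\[
M_q'+\frac c2\,\lambda\int(I_1+I_2)\,dx\le C\int I_2\,dx .
\]
We have $\sum_VV^{q+\gamma}\rho_V\rho_{\le V}\le2(I_1+I_2)$, and $I_2\le C\sum_VV^{q+\gamma}\rho_V^2$ by the Cauchy--Schwarz inequality. Integration in time completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{P:X}}

We need a form of the Strichartz estimate which is linear in the source.

\begin{lem}\label{L:str}
Let $u\in C([0,T];L^1)$ satisfy $0\le u\le1$ and $Du\le S$, where $0\le S\in L^1_{t,x,v}$. Then
\[
\int_0^T\!\!\int\Big(\int u\,dv\Big)^2dxdt\le C\sup_t\|u(t)\|_{L^1}^{1/2}\Big(\|u(0)\|_{L^1}+\|Su^{1/3}\|_{L^1_{t,x,v}}\Big).
\]
\end{lem}
\begin{proof}
Let $a=\sup_t\iint u^{4/3}dxdv$, which we may assume positive, and $\beta=\frac43\|Su^{1/3}\|_{L^1}$. Since $Du^{4/3}\le\frac43Su^{1/3}$, we have $a\le\|u(0)\|_{L^1}+\beta$. Also $a\le\sup_t\|u(t)\|_{L^1}$. Divide $[0,T]$ into at most $1+\beta/a$ intervals, on each of which the integral of $\frac43Su^{1/3}$ is at most $a$. On such an interval $[t_1,t_2]$ we have $u(t)\le U(t)F$, where
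\[
F^{4/3}=u^\#(t_1)^{4/3}+\frac43\int_{t_1}^{t_2}(Su^{1/3})^\#dt,\qquad\iint F^{4/3}dxdv\le2a .
\]
By~\eqref{strichartz}, each interval contributes at most $Ca^{3/2}$. The total is at most $Ca^{1/2}(a+\beta)$.
\end{proof}

By~\eqref{energy}, $X_V\le2\pi ET$. So in proving Proposition~\ref{P:X} we may restrict the sum on the left to $V\ge V_0$, with $V_0$ depending on $\varepsilon$.

\medskip\noindent{\bf Case 1: $\gamma<1$.}
Apply Lemma~\ref{L:str} with $u=f_V$ and $S=\mathbf 1_V\Gamma$. By~\eqref{energy},
\[
VX_V\le C\|\mathbf 1_Vf_0\|_{L^1}+C\sum_{W\ge V/2}\cC_W .
\]
Hence $\sum_{V\ge V_0}V^{q+\gamma}X_V\le C+CV_0^{\gamma-1}\sum_WW^q\cC_W$, and we take $V_0$ large.

\medskip\noindent{\bf Case 2: $\gamma=1$.}
The argument above now gives no small factor. We recover one from the weight $u^{1/3}$ in Lemma~\ref{L:str}, by a second use of Theorem~\ref{T:gain}. Let $H\ge1$ be a dyadic number. For each $V$ write $f_V=g+h$, where
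\begin{align*}
Dg+\nu g&=S:=\mathbf 1_V\sum_{V/2\le W\le HV}\Gamma_W,&g(0)&=0,\\
Dh+\nu h&=\mathbf 1_V\sum_{W>HV}\Gamma_W,&h(0)&=f_V(0).
\end{align*}
Both functions are nonnegative, hence at most $f_V$. Denote their densities by $\rho_g$ and $\rho_h$. Lemma~\ref{L:str} gives
\begin{equation}\label{hpart}
V\int_0^T\!\!\int\rho_h^2\,dxdt\le C\|\mathbf 1_Vf_0\|_{L^1}+C\sum_{W>HV}\cC_W,
\end{equation}
with $C$ independent of $H$.

Next we bound $\rho_g$ pointwise. By~\eqref{Ginf},
\[
\rho_g(t,x)\le C_HV\sum_{V/2\le W\le HV}\int_0^t\int_{|v|\le2V}(\rho_W\rho)^{1/2}(t-\tau,x-\tau v)\,dvd\tau .
\]
The inner integral is $4\pi V^2$ times the mean of $(\rho_W\rho)^{1/2}$ over a disk of radius $R=2\tau V$. By Theorem~\ref{T:density}, the means of $\rho$ and $\rho_W$ over this disk are at most $CR^{-4/5}$. By~\eqref{energy}, the mean of $\rho_W$ is also at most $CR^{-2}V^{-2}$. The Cauchy--Schwarz inequality gives
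\begin{equation}\label{rhog}
\rho_g\le C_HV^2\int_0^\infty\min\{R^{-4/5},V^{-1}R^{-7/5}\}\,dR\le C_HV^{5/3}.
\end{equation}
Thus $\|g\|_{L^{3/2}_v}\le\rho_g^{2/3}\le C_HV^{5/9}\rho_V^{1/3}$. By H\"older's inequality and~\eqref{G3},
\[
\int Sg\,dv\le C_H\lambda V^{8/9}\sum_{V/2\le W\le HV}\rho_V^{1/3}\rho_W^{2/3}\rho_{\le W}\le C_H\lambda V^{8/9}\sum_{V/2\le W\le HV}\rho_W\rho_{\le W}.
\]
In the last step we used $\rho_V^{1/3}\rho_W^{2/3}\le\rho_V+\rho_W$ and $\rho_V\rho_{\le HV}\le\sum_{V\le W\le HV}\rho_W\rho_{\le W}$. Therefore
\[
\|Sg\|_{L^1_{t,x,v}}\le C_HV^{-1/9}\sum_{W\ge V/2}\cC_W,\qquad\text{while}\quad\|S\|_{L^1_{t,x,v}}\le C\sum_{W\ge V/2}\cC_W .
\]
Since $\|Sg^{1/3}\|_{L^1}\le\|S\|_{L^1}^{2/3}\|Sg\|_{L^1}^{1/3}$, Lemma~\ref{L:str} yields
\begin{equation}\label{gpart}
V\int_0^T\!\!\int\rho_g^2\,dxdt\le C_HV^{-1/27}\sum_{W\ge V/2}\cC_W .
\end{equation}
We multiply~\eqref{hpart} and~\eqref{gpart} by $V^q$ and sum:
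\[
\sum_{V\ge V_0}V^{q+1}X_V\le C+\big(CH^{-q}+C_HV_0^{-1/27}\big)\sum_WW^q\cC_W .
\]
It remains to choose first $H$ and then $V_0$ large. This proves Proposition~\ref{P:X}, and with it Theorems~\ref{T:moments} and~\ref{T:apriori}.\qed

\section{Well-posedness}\label{S6}

We prove Theorem~\ref{T:main} in the following form. Finite energy solutions of~\eqref{BFDl} are defined by~\eqref{mild}, with $\lambda Q$ in place of $Q$.

\begin{prop}\label{P:wp}
Let $f_0\in\cD$ and let $\lambda:[0,T]\to[0,1]$ be measurable. Then~\eqref{BFDl} has a finite energy solution on $[0,T]$ which conserves mass, momentum and energy and satisfies~\eqref{decay} and~\eqref{stab}. It is the only finite energy solution with datum $f_0$ on any interval $[0,T']\subset[0,T]$.
\end{prop}

Theorem~\ref{T:main} follows by taking $\lambda=1$ and $T$ arbitrary.

\subsection{Stability and uniqueness}

We estimate only the positive part of the difference of two solutions, and recover the rest from the energy inequality. This device comes from the spatially homogeneous theory; see~\cite{Lu99,LW03}.

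\begin{lem}\label{L:stab}
Let $0\le f,g\le1$ solve $Df=\lambda Q(f)+r_1$ and $Dg=\lambda Q(g)+r_2$ on $[0,T]$, with $r_1,r_2\in L^1([0,T];L^1_2)$. Suppose that for all $t$
\[
\|f(t)\|_{L^1_2}\le\|f(0)\|_{L^1_2}<\infty,\qquad\|g(t)\|_{L^1_2}=\|g(0)\|_{L^1_2},\qquad\|\lr{v}^6g(t)\|_{L^1\cap L^\infty}\le\Lambda .
\]
Then $h=g-f$ satisfies
\[
\sup_{[0,T]}\|h\|_{L^1_2}\le C(\Lambda,T)\Big(\|h(0)\|_{L^1_2}+\int_0^T\|r_1-r_2\|_{L^1_2}dt\Big).
\]
\end{lem}
\begin{proof}
Let $\phi=\lr{v}^2$ and $\chi=\mathbf 1_{\{h>0\}}$. We have $\int\lr{v}^3g\,dv\le C$. Since $|v'-v'_*|^\gamma\le2\lr{v'}\lr{v'_*}$, \eqref{carleman} gives
\begin{equation}\label{Qbd}
Q^+(\phi g,\phi g)\le C\int_{S^1}\int_\R\lr{v+s\omega}^{-3}ds\int_\R\lr{v+r\omega^\perp}^{-3}dr\,d\omega\le C .
\end{equation}
Along characteristics, $Dh_+=\chi(\lambda Q(g)-\lambda Q(f)+r_2-r_1)$. We multiply by $\phi$ and integrate in $(t,x,v)$. Both parts of $\phi Q(g)$ are integrable. The loss part of $\chi\phi Q(f)$ is at most $\phi Q^-(g,f)$, which is integrable. The remaining term, the gain part of $\lambda\chi\phi Q(f)$, has a sign, so the identity shows that it is integrable too. We may therefore use~\eqref{weak} with the test function $\chi\phi$. The resulting integrand is $\lambda B/2$ times
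\[
(gg_*-ff_*)\,P_f\,\Delta(\chi\phi)+gg_*(P_g-P_f)\,\Delta(\chi\phi).
\]

The second term is at most $2\phi g\,\phi_*g_*(|h'|+|h'_*|)$. By~\eqref{Qbd} it contributes at most $C\|h\|_{L^1}$ at each time.

Consider the first term. If $\chi=\chi_*=1$, then $gg_*\ge ff_*$ and $\Delta(\chi\phi)\le0$. If $\chi=\chi_*=0$, both inequalities are reversed. In these two cases the term is nonpositive. If $\chi=1$ and $\chi_*=0$, then
\[
gg_*-ff_*=|h|g_*-f|h_*|,\qquad-\phi\le\Delta(\chi\phi)\le\phi_*,\qquad f\le g,
\]
so the term is at most $|h|g_*\phi_*+g\phi|h_*|$. The last case is symmetric. Hence the first term contributes at most $C\|h\|_{L^1_2}$, and
\[
\|h_+(t)\|_{L^1_2}\le\|h_+(0)\|_{L^1_2}+\int_0^t\big(C\|h\|_{L^1_2}+\|r_1-r_2\|_{L^1_2}\big)ds .
\]
Finally $|h|=2h_++f-g$, so the assumptions on the energies give
\[
\|h(t)\|_{L^1_2}-\|h(0)\|_{L^1_2}\le2\big(\|h_+(t)\|_{L^1_2}-\|h_+(0)\|_{L^1_2}\big).
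\]
Gronwall's lemma completes the proof.
\end{proof}

\subsection{Solving the full equation}

\begin{proof}[Proof of Proposition~\ref{P:wp}]
The solution of~\eqref{trunc} satisfies $Df^n=\lambda Q(f^n)+r^n$, with $r^n=\lambda(Q_n-Q)(f^n)$. Where $B_n\ne B$ we have $\lr{v}^2+\lr{v_*}^2\ge n^2$. By Theorem~\ref{T:apriori},
\[
\|r^n(t)\|_{L^1_2}\le Cn^{-2}\int\Big(\int\lr{v}^5f^n\,dv\Big)^2dx\le Cn^{-2}.
\]
Each $f^n$ conserves its $L^1_2$ norm. By Lemma~\ref{L:stab}, $f^n$ converges in $L^1_2$, uniformly on $[0,T]$. The limit $f$ inherits the Pauli bound, the conservation laws and the bounds of Theorem~\ref{T:apriori}. With $h=f-f^n$ we have
\[
|ff_*P_f-f^nf^n_*P_{f^n}|\le|h|f_*+f^n|h_*|+ff_*(|h'|+|h'_*|).
\]
Together with~\eqref{Qbd}, this gives $\|Q(f)-Q(f^n)\|_{L^1}\le C\|h\|_{L^1_2}\to0$. So $f$ is a finite energy solution. Lemma~\ref{L:stab}, with this solution in the role of $g$ and with $r_1=r_2=0$, gives~\eqref{stab} and uniqueness.
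\end{proof}

\subsection{Uniform bounds and scattering}

We use the classical projective symmetry of free transport to map $[0,\infty)$ to a bounded interval.

\begin{proof}[Proof of Theorem~\ref{T:scat}]
Let $f$ be the solution of Theorem~\ref{T:main} and let $\alpha\in\{1,2\}$. Define $\tilde f(s,y,w)=f(t,x,v)$, where
\[
s=\frac t{1+\alpha t},\qquad y=\frac x{1+\alpha t},\qquad w=v-\alpha(x-tv).
\]
Then $Dw=0$, $Ds=(1+\alpha t)^{-2}$ and $Dy=(1+\alpha t)^{-2}w$. For fixed $(t,x)$, the map $v\mapsto w$ is a dilation by $1+\alpha t$ followed by a translation. Hence
\begin{equation}\label{Qconf}
Q(f)(t,x,v)=(1+\alpha t)^{-2-\gamma}Q(\tilde f)(s,y,w).
\end{equation}
So $\tilde f$ solves~\eqref{BFDl} for $0\le s<1/\alpha$, with $\lambda(s)=(1-\alpha s)^\gamma\in[0,1]$. Its datum $f_0(y,w+\alpha y)$ belongs to $\cD$.

We check that $\tilde f$ is a finite energy solution. The map $(x,v)\mapsto(y,w)$ has Jacobian one, so $\|\tilde f(s)\|_{L^1_2}=\iint\psi f\,dxdv$ with $\psi=\lr{v-\alpha(x-tv)}^2$. The local conservation of mass, tested against $\min\{|x|,R\}^2$, shows that $\iint|x|^2f$ is bounded on bounded time intervals. For each $(t,x)$ the function $\psi$ is a collision invariant, and $D\psi=0$. Test~\eqref{BFD} against $\psi$ times a smooth cutoff to $|x|\le 2R$ which equals one for $|x|\le R$. For $R\ge1$ the error is at most
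\[
C_t\int_0^t\!\!\iint_{|x|\ge R}\big(\lr{v}^3+|x||v|\big)f\,dxdv\,dt',
\]
which tends to zero as $R\to\infty$. Thus $\iint\psi f$ is constant.

By uniqueness, $\tilde f$ agrees on $[0,1/\alpha)$ with the solution that Proposition~\ref{P:wp} provides on the closed interval $[0,1/\alpha]$. Therefore $\tilde f\le C_m\lr{w}^{-m}$ for all $m$, uniformly in $s$. Arguing as for~\eqref{Qbd} and using $\lr{w}\le\lr{w'}\lr{w'_*}$, we also get $|Q(\tilde f)|\le C_m\lr{w}^{-m}$ for all $m$. By~\eqref{Qconf},
\[
f^\#(t,x,v)+(1+t)^{2+\gamma}|Q(f)^\#(t,x,v)|\le C_m\lr{v-\alpha x}^{-m},\qquad\alpha=1,2 .
\]
Since $\max\{\lr{v-x},\lr{v-2x}\}\ge c(1+|x|+|v|)$, this proves~\eqref{unif}. It also proves~\eqref{rate}, with $f_\infty=f_0+\int_0^\infty Q(f)^\#dt$.
\end{proof}

\section{Some tools}\label{S7}

The Radon transform in the plane is $\mathcal Rh(\xi,\sigma)=\int_\R h(\sigma\xi+r\xi^\perp)\,dr$, for $\xi\in S^1$ and $\sigma\in\R$.

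\begin{thm}[Oberlin and Stein~\cite{OS82}]\label{T:OS}
We have $\|\mathcal Rh\|_{L^3(S^1\times\R)}\le C\|h\|_{L^{3/2}(\R^2)}$.
\end{thm}

We use two estimates for free transport in $\R^2\times\R^2$. The first follows from the substitution $y=x-tv$ and Minkowski's inequality. The second is a non-endpoint Strichartz estimate.

\begin{thm}[\cite{CP96,KT98,Ovc11}]
For $t>0$ and $1\le p\le r\le\infty$,
\begin{equation}\label{disp}
\|U(t)F\|_{L^r_xL^p_v}\le t^{-2(\frac1p-\frac1r)}\|F\|_{L^p_xL^r_v}.
\end{equation}
Moreover,
\begin{equation}\label{strichartz}
\|U(t)F\|_{L^2_tL^2_xL^1_v}\le C\|F\|_{L^{4/3}_{x,v}}.
\end{equation}
\end{thm}

In the last tool the divergence is taken row by row, and $\|\cdot\|_{\mathcal M}$ is the total mass of a measure.

\begin{thm}[Serre~\cite{Ser18,Ser19}]
Let $A$ be an integrable, compactly supported field of symmetric positive semidefinite $3\times3$ matrices on $\R^3$, such that $\operatorname{Div}A$ is a finite measure. Then
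\[
\int_{\R^3}\sqrt{\det A}\le C\|\operatorname{Div}A\|_{\mathcal M}^{3/2}.
\]
\end{thm}

Write the variables as $(t,x)\in\R\times\R^2$. Suppose that the divergence of the first row has mass at most $d_0>0$, and that of the other two rows has mass at most $d_1>0$. Apply the theorem to $JA(t/\mu,x)J$ with $J=\operatorname{diag}(\mu,1,1)$. This gives $\mu^2\int\sqrt{\det A}\le C(\mu^2d_0+\mu d_1)^{3/2}$. With $\mu=d_1/d_0$ we obtain
\begin{equation}\label{serre2}
\int_{\R^3}\sqrt{\det A}\le C\,d_0^{1/2}d_1 .
\end{equation}

\end{document}
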